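\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\bC}{\mathbf{C}}
\newcommand{\bff}{\mathbf{f}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\sO}{\mathscr{O}}
\newcommand{\abs}[1]{{|{#1}|}}
\newcommand{\rd}[1]{{\lfloor{#1}\rfloor}}

\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title{Orders of contact on real hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

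\begin{abstract}
We prove, without any assumption of pseudoconvexity, that a finite D'Angelo type of a smooth real hypersurface in $\bC^n$ is a rational number computed by a curve of bounded multiplicity. We find the optimal constant in D'Angelo's local bound for the type, and in $\bC^3$ we obtain a sharp bound and the complete list of types.
\end{abstract}

\maketitle

\section{Introduction}
The type of a real hypersurface, introduced by D'Angelo \cite{DA82}, measures how closely a possibly singular holomorphic curve can touch the hypersurface. Its finiteness is the basic non-degeneracy condition in several complex variables. On the boundary of a pseudoconvex domain, it is equivalent to a subelliptic estimate for the $\bar\partial$-Neumann problem on $(0,1)$-forms \cite{C83}, \cite{C87}.

Let $M$ be a smooth real hypersurface in $\bC^n$ for $n\ge2$, defined about a point $p$ by a function $r$. The \textit{type} of $M$ at $p$ is
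\[
\Delta(M,p)=\sup_\gamma\frac{\ord(r\circ\gamma)}{\mult\gamma},
\]
where $\gamma\colon(\bC,0)\to(\bC^n,p)$ runs over the non-constant holomorphic germs and $\mult\gamma$ is the order of $\gamma-p$. We say that $\gamma$ \textit{computes} the type if it attains the supremum.

The definition raises several questions. Is the supremum attained? Is it rational, and which numbers occur? How far can it jump at nearby points? D'Angelo compared the type with the supremum $\tau$ of the \L ojasiewicz exponents of a family of holomorphic ideals, through the inequalities
\begin{equation}\label{eqn:DA}
\tau\le\Delta(M,p)\le2\tau.
\end{equation}
He deduced that $\Delta(M,p)\le2\Delta(M,p_0)^{n-1}$ for $p$ near $p_0$. For a general hypersurface, the gap between the two sides of \eqref{eqn:DA} hides the exact value of the type, and as far as we know the questions above have remained open. In this paper we replace \eqref{eqn:DA} by an equality and derive the following theorems.

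\begin{theorem}[Discreteness]\label{thm:main}
Fix $n\ge2$ and a real number $c$. Then
\[
\{\Delta(M,p)\mid\textup{$p\in M$ a smooth real hypersurface in $\bC^n$},\ \Delta(M,p)\le c\}
\]
is a finite set of rational numbers.
\end{theorem}

\begin{theorem}[Boundedness]\label{thm:curve}
Let $M$ be a smooth real hypersurface in $\bC^n$. If $T=\Delta(M,p)$ is finite, then it is computed by a curve $\gamma$ with $\mult\gamma\le T^{n-2}$.
\end{theorem}

\begin{theorem}[Local bound]\label{thm:local}
Let $n\ge3$.
\begin{enumerate}
\item\label{itm:local-upper}
If a smooth real hypersurface $M$ in $\bC^n$ has finite type $T$ at $p_0$, then for all $p\in M$ near $p_0$,
\[
\Delta(M,p)\le(\rd{T}-1)T^{n-2}.
\]
\item\label{itm:local-lower}
For every integer $T\ge2n-2$, there exists a real algebraic hypersurface $M$ in $\bC^n$, smooth and of type $T$ at a point $p_0$, which has points $p$ arbitrarily close to $p_0$ with
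\[
\Delta(M,p)\ge T(T-1)\cdots(T-n+2).
\]
\end{enumerate}
\end{theorem}

Thus the least constant $C$ for which $\Delta(M,p)\le C\Delta(M,p_0)^{n-1}$ always holds near $p_0$ is one. For $n=3$, the two bounds in the theorem coincide and equal $T(T-1)$. For $n\ge4$, they agree to leading order in $T$, and we do not determine the lower-order terms.

\begin{theorem}[Types in dimension three]\label{thm:three}
The finite types of smooth real hypersurfaces in $\bC^3$ are exactly the integers $N\ge2$ and the numbers $N+b/a$ for integers $N,a,b$ with $0<b<a\le N-2$.
\end{theorem}

The list begins with $2,3,4,\frac{9}{2},5,\frac{16}{3},\frac{11}{2},\frac{17}{3},6$.

The method also applies to the \textit{$q$-type} $\Delta_q(M,p)$ for $1\le q\le n-1$. This is the infimum, over the complex affine subspaces $P$ of dimension $n-q+1$ through $p$, of the supremum of $\ord(r\circ\gamma)/\mult\gamma$ for curves $\gamma$ in $P$.

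\begin{corollary}\label{crl:main}
Let $M$ be a smooth real hypersurface in $\bC^n$.
\begin{enumerate}
\item\label{itm:main-q}
If $T=\Delta_q(M,p)$ is finite, then it is attained by some subspace $P$ and some curve in $P$, and it is a rational number with denominator at most $T^{n-q}$.
\item\label{itm:main-semi}
For a real number $c\ge2$, the condition $\Delta(M,p)\ge c$ is semi-algebraic in the Taylor coefficients of $r$ at $p$ of degree less than $c$. In particular, it defines a semi-analytic subset of $M$ when $M$ is real analytic.
\end{enumerate}
\end{corollary}

For holomorphic ideals in place of real hypersurfaces, the rationality is due to Lejeune-Jalabert and Teissier \cite{LT08}, and the curves which compute the exponent were studied in \cite{HLaxv}, \cite{MN05}. P\l oski \cite{P88} showed that the non-integral exponents in two variables are the numbers $N+b/a$ with $0<b<a<N$. When $M$ is pseudoconvex, D'Angelo proved that $\Delta(M,p)=2\tau$ and obtained the sharp local bound $T^{n-1}/2^{n-2}$ \cite{DA82}, \cite{DA93}. In that case, Theorems~\ref{thm:main} and~\ref{thm:curve} follow from his equality and the results on ideals. Our contribution is the removal of the positivity assumption. Theorem~\ref{thm:local}(\ref{itm:local-lower}) shows that the pseudoconvex bound fails without it.

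The proof runs as follows. After truncation, the defining function is a Hermitian form on a finite-dimensional space $V$ of holomorphic functions. A basis $f_1,\ldots,f_u$ of $V$ expresses it as $\sum c_{ij}f_i\bar f_j$, and we consider the holomorphic ideal generated by the products $f_if_j$ with $c_{ij}\neq0$. If the basis is adapted to a curve, then the ideal and the function have the same order along the curve (Proposition~\ref{prp:adapted}). It follows that the type is the \L ojasiewicz exponent of one of these ideals (Theorem~\ref{thm:ideal}).

For the local bound, we take the limit of bases adapted to curves of high contact at nearby points. The use of a compact family of ideals together with the semi-continuity of colength is D'Angelo's idea. To reach a sharp bound, we cut by a single factor of one of the products rather than by a member of the ideal, and estimate the colength by a weighted form of B\'ezout's inequality along the curve (Lemma~\ref{lem:bezout}). The product structure also accounts for the difference between Theorem~\ref{thm:three} and P\l oski's list (Section~\ref{sct:two}).

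\section{Preliminaries}
Smooth means of class $C^\infty$. Let $\sO$ be the ring of germs of holomorphic functions at the origin of $\bC^d$ for $d\ge1$, and let $\fm$ be its maximal ideal. The \textit{order} $\ord f$ of a complex-valued smooth germ $f$ is the order of its Taylor series, which may be infinite. A \textit{curve} is a non-constant holomorphic germ $\gamma\colon(\bC,0)\to(\bC^d,0)$, and $t$ denotes the coordinate of the source. We set $\ord_\gamma f=\ord(f\circ\gamma)$. For an ideal $\fa$ in $\sO$, we write $\ord_\gamma\fa$ for the minimum of $\ord_\gamma f$ over $f\in\fa$. Thus $\mult\gamma=\ord_\gamma\fm$.

The \textit{type} of a smooth germ $\rho$ and the \textit{\L ojasiewicz exponent} of an ideal $\fa$ are
\[
\Delta(\rho)=\sup_\gamma\frac{\ord_\gamma\rho}{\mult\gamma},\qquad L(\fa)=\sup_\gamma\frac{\ord_\gamma\fa}{\mult\gamma}.
\]
If $\ord(\rho-\rho')\ge l$, then every curve $\gamma$ of multiplicity $e$ satisfies
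\begin{equation}\label{eqn:truncate}
\min\{\ord_\gamma\rho,le\}=\min\{\ord_\gamma\rho',le\},
\end{equation}
and hence $\min\{\Delta(\rho),l\}=\min\{\Delta(\rho'),l\}$.

We refer to \cite{HS06} for integral closures, reductions and the Samuel multiplicity $\mu$. For $d\ge2$, a \textit{Rees divisor} of an $\fm$-primary ideal is an exceptional prime divisor on its normalised blow-up. We use two classical facts.

\begin{theorem}\label{thm:rees}
Suppose that $d\ge2$. Let $\fa$ be an $\fm$-primary ideal with Rees divisors $E_1,\ldots,E_s$.
\begin{enumerate}
\item\label{itm:rees-closure}
\textup{(\cite{LT08})}\;
An ideal $\fb$ lies in the integral closure of $\fa^e$ if and only if $\ord_{E_i}\fb\ge e\ord_{E_i}\fa$ for all $i$, if and only if $\ord_\gamma\fb\ge e\ord_\gamma\fa$ for all curves $\gamma$.
\item\label{itm:rees-degree}
\textup{(\cite{R61})}\;
There exist positive integers $d_1,\ldots,d_s$ such that $\mu(\fa(\sO/g\sO))=\sum_id_i\ord_{E_i}g$ for all non-zero $g\in\fm$.
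\end{enumerate}
\end{theorem}

The next consequence is known in substance \cite{HLaxv}, \cite{LT08}, \cite{P88}. We include a proof in the form that we need.

\begin{proposition}\label{prp:exponent}
Let $\fa\subset\fm$ be an ideal such that $T=L(\fa)$ is finite. Then $\fa$ is $\fm$-primary and the following hold.
\begin{enumerate}
\item\label{itm:exponent-rees}
If $d\ge2$, then $T=\ord_E\fa/\ord_E\fm$ for some Rees divisor $E$ of $\fa$.
\item\label{itm:exponent-mult}
If $d\ge2$, then $\mu(\fa(\sO/g\sO))\le T^{d-1}\ord g$ for all non-zero $g\in\fm$.
\item\label{itm:exponent-curve}
There exists a curve $\gamma$ with $\mult\gamma\le T^{d-1}$ and $\ord_\gamma\fa=T\mult\gamma$.
\end{enumerate}
\end{proposition}

\begin{proof}
The zero locus of $\fa$ contains no curves, so $\fa$ is $\fm$-primary. If $d=1$, then $\fa=\fm^T$ and the identity is a required curve.

Suppose that $d\ge2$. Choose a Rees divisor $E$ which maximises the ratio of $m=\ord_E\fa$ to $e=\ord_E\fm$. By Theorem~\ref{thm:rees}(\ref{itm:rees-closure}), $\fm^m$ lies in the integral closure of $\fa^e$ and $T\le m/e$. A disc transversal to $E$ at a general point maps to a curve $\gamma$ with $\ord_\gamma\fa=m$ and $\mult\gamma=e$. Hence $T=m/e$.

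The integral dependence persists in the ring $\sO/g\sO$, which has dimension $d-1$ and multiplicity $\ord g$. Thus $e^{d-1}\mu(\fa(\sO/g\sO))\le m^{d-1}\ord g$, which is the second assertion. For a linear function $g$, this and Theorem~\ref{thm:rees}(\ref{itm:rees-degree}) give $e\le\ord_Eg\le T^{d-1}$.
\end{proof}

A polynomial in $z_1,\ldots,z_d,\bar z_1,\ldots,\bar z_d$ is said to be \textit{mixed} if each of its monomials is divisible by some $z_i\bar z_j$. The following standard normalisation, as in \cite{DA82}, reduces a hypersurface to a mixed polynomial in one fewer variable.

\begin{lemma}\label{lem:normal}
Let $M$ be a smooth real hypersurface in $\bC^n$ defined about $p_0$ by $r$, and let $l\ge2$ be an integer. Then for $p\in M$ near $p_0$, there exists a holomorphic embedding $\iota_p\colon(\bC^{n-1},0)\to(\bC^n,p)$ such that the Taylor polynomial $\rho_p$ of $r\circ\iota_p$ of degree less than $l$ is mixed, depends continuously on $p$ and satisfies
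\[
\min\{\Delta(M,p),l\}=\min\{\Delta(\rho_p),l\}\ge2.
\]
\end{lemma}

\begin{proof}
We may assume that $\partial r/\partial z_n$ does not vanish at $p_0$. Write $r=2\re h_p+r_p'+r_p''$, where $h_p$ and $r_p'$ are the holomorphic and mixed parts of the Taylor polynomial at $p$ of degree less than $l$. The functions $z_1-p_1,\ldots,z_{n-1}-p_{n-1},h_p$ are coordinates centred at $p$. Let $\iota_p$ be the parametrisation of the divisor $(h_p=0)$ by the first $n-1$ of them. Its Taylor coefficients are continuous in $p$, and so are those of $\rho_p$. Since $r\circ\iota_p$ agrees with $r_p'\circ\iota_p$ below degree $l$, the polynomial $\rho_p$ is mixed and in particular $\Delta(\rho_p)\ge2$.

Curves in $(h_p=0)$ show that the left-hand side of the asserted equality is at least the right-hand side. Conversely, let $\gamma=(\gamma',\gamma_n)$ be a curve of multiplicity $e$ in the above coordinates and set $m=\min\{\ord_\gamma r,le\}$. We may assume that $m>e$. Every monomial in $r_p'\circ\gamma$ is divisible by $t\bar t$. Hence $t^a$ has the same coefficient in $r\circ\gamma$ and in $\gamma_n=h_p\circ\gamma$ for $a<m$, so that $\ord\gamma_n\ge m$. Then $\gamma'$ has multiplicity $e$, and $r\circ\gamma-r\circ\iota_p\circ\gamma'=O(\abs{\gamma_n})$ has order at least $m$. By \eqref{eqn:truncate}, $\ord_{\gamma'}\rho_p\ge m$.
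\end{proof}

\begin{remark}\label{rmk:normal}
If $M$ is defined by $2\re z_n+r'$ for a real-valued mixed polynomial $r'$, then the construction at the origin gives $h_0=z_n$ for all $l$. Thus $\Delta(M,0)=\Delta(r'|_{z_n=0})$.
\end{remark}

\section{Ideals of products}
Let $V$ be a finite-dimensional vector subspace of $\sO$ equipped with a positive definite Hermitian inner product. Let $V\bar V$ denote the span of the germs $f\bar g$ for $f,g\in V$. If $\bff=(f_1,\ldots,f_u)$ is a basis of $V$, then the $f_i\bar f_j$ form a basis of $V\bar V$, because $z$ and $\bar z$ are independent variables in a Taylor series.

\begin{definition}
For $\rho=\sum_{i,j}c_{ij}f_i\bar f_j$ in $V\bar V$, we define $\fa(\rho,\bff)$ to be the ideal in $\sO$ generated by the products $f_if_j$ with $c_{ij}\neq0$.
\end{definition}

\begin{definition}
The basis $\bff$ is \textit{adapted} to a curve $\gamma$ if $\ord_\gamma f_1\le\cdots\le\ord_\gamma f_u$ and the finite values amongst these orders are distinct.
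\end{definition}

Every curve $\gamma$ admits an adapted orthonormal basis. Indeed, the subspaces $V_\nu=\{f\in V\mid\ord_\gamma f\ge\nu\}$ satisfy $\dim V_\nu/V_{\nu+1}\le1$. Take a unit vector in $V_\nu$ orthogonal to $V_{\nu+1}$ whenever these two spaces differ, and append an orthonormal basis of $\bigcap_\nu V_\nu$.

\begin{proposition}\label{prp:adapted}
For $\rho\in V\bar V$, a basis $\bff$ and a curve $\gamma$, one has
\[
\ord_\gamma\rho\ge\ord_\gamma\fa(\rho,\bff),
\]
with equality if $\bff$ is adapted to $\gamma$. In particular, $L(\fa(\rho,\bff))\le\Delta(\rho)$.
\end{proposition}

\begin{proof}
Set $\nu_i=\ord_\gamma f_i$. Both $f_i\bar f_j$ and $f_if_j$ have order $\nu_i+\nu_j$ along $\gamma$, which proves the inequality.

Suppose that $\bff$ is adapted. We may assume that $m=\ord_\gamma\fa(\rho,\bff)$ is finite. For finite $\nu_i$, let $\alpha_it^{\nu_i}$ be the leading term of $f_i\circ\gamma$. The part of degree $m$ in $\rho\circ\gamma$ is
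\[
\sum_{\nu_i+\nu_j=m}c_{ij}\alpha_i\bar\alpha_j\,t^{\nu_i}\bar t^{\nu_j}.
\]
Different pairs $(i,j)$ contribute different monomials to this sum, and at least one of the $c_{ij}$ in it is non-zero. Hence the sum does not vanish.
\end{proof}

Although the ideal depends on the curve, the discreteness of \L ojasiewicz exponents allows us to select a single one.

\begin{theorem}\label{thm:ideal}
Let $\rho\in V\bar V$ vanish at the origin. Let $l$ be a positive integer and set $T=\min\{\Delta(\rho),l\}$.
\begin{enumerate}
\item\label{itm:ideal-basis}
There exists a basis $\bff$ of $V$ such that $T=L(\fa(\rho,\bff)+\fm^l)$.
\item\label{itm:ideal-curve}
There exists a curve $\gamma$ with $\mult\gamma\le T^{d-1}$ and $\ord_\gamma\rho\ge T\mult\gamma$.
\end{enumerate}
\end{theorem}

\begin{proof}
For each curve $\delta$, choose a basis $\bff_\delta$ adapted to it and set $\fa_\delta=\fa(\rho,\bff_\delta)+\fm^l$. By Proposition~\ref{prp:adapted},
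\[
1\le\min\Bigl\{\frac{\ord_\delta\rho}{\mult\delta},l\Bigr\}=\frac{\ord_\delta\fa_\delta}{\mult\delta}\le L(\fa_\delta)\le T.
\]
Hence $\fa_\delta\subset\fm$, and $T$ is the supremum of the $L(\fa_\delta)$. By Proposition~\ref{prp:exponent}(\ref{itm:exponent-curve}), these are rational numbers between $1$ and $T$ with denominator at most $T^{d-1}$. There are only finitely many such numbers, so $T=L(\fa_\delta)$ for some $\delta$. The curve $\gamma$ which Proposition~\ref{prp:exponent}(\ref{itm:exponent-curve}) provides for this $\fa_\delta$ has $\ord_\gamma\rho\ge\ord_\gamma\fa_\delta=T\mult\gamma$.
\end{proof}

\section{Limits of adapted bases}
Throughout this section, we assume that $d\ge2$. We start with a lower bound for the colength of a complete intersection in terms of orders along one curve.

\begin{lemma}\label{lem:bezout}
Let $\gamma$ be a curve of multiplicity $e$, let $m$ be a positive integer and let $g\in\fm$. Suppose that each of $h_2,\ldots,h_d$ is a linear combination of products $ff'$ with $f,f'\in\fm$ such that
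\[
\ord_\gamma f+\ord_\gamma f'\ge m,\qquad\max\{\ord_\gamma f,\ord_\gamma f'\}\le\ord_\gamma g.
\]
Then the ideal $\fq=(g,h_2,\ldots,h_d)\sO$ satisfies $\dim\sO/\fq\ge m/e$.
\end{lemma}

\begin{proof}
We may assume that $\fq$ is $\fm$-primary. After permuting the coordinates and changing the parameter, we can write $\gamma(t)=(t^e,\gamma_2(t),\ldots,\gamma_d(t))$. Set $w=\min\{\ord_\gamma g,m\}$ and consider the germ of the map
\[
\pi(t,y_2,\ldots,y_d)=(t^e,\gamma_2(t)+y_2^w,\ldots,\gamma_d(t)+y_d^w).
\]
It is finite and flat of degree $ew^{d-1}$. For $f\in\sO$, the pull-back $\pi^*f$ is congruent to $f\circ\gamma$ modulo $(y_2^w,\ldots,y_d^w)$, and hence
\[
\ord\pi^*f\ge\min\{\ord_\gamma f,w\}.
\]
In particular, $\ord\pi^*g\ge w$. Each product $ff'$ in the statement has $\ord\pi^*(ff')\ge m$. This is immediate if $w=m$, and otherwise it holds because both $\ord_\gamma f$ and $\ord_\gamma f'$ are at most $w$. Thus $\ord\pi^*h_i\ge m$.

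The local intersection number of $d$ divisors in $\bC^d$ is at least the product of their multiplicities \cite[corollary~12.4]{F98}. Therefore
\[
ew^{d-1}\dim\sO/\fq\ge wm^{d-1}.
\]
The lemma follows since $w\le m$ and $d\ge2$.
\end{proof}

\begin{theorem}\label{thm:limit}
Let $V$ be a finite-dimensional subspace of $\fm$, and let $\{\rho_k\}_k$ be a sequence in $V\bar V$ which converges to $\rho$. If $T=\Delta(\rho)$ is finite, then
\[
\Delta(\rho_k)\le(\rd{T}-1)T^{d-1}
\]
for all but finitely many $k$.
\end{theorem}

\begin{proof}
Set $N=\rd{T}$ and $B=(N-1)T^{d-1}$. We shall derive a contradiction from the assumption that $\Delta(\rho_k)>B$ for all $k$.

\textit{Step}~1.
For each $k$, choose a curve $\gamma_k$ of multiplicity $e_k$ and an integer $m_k$ such that
\[
Be_k<m_k\le\ord_{\gamma_k}\rho_k.
\]
Take an orthonormal basis $(f_{k1},\ldots,f_{ku})$ of $V$ adapted to $\gamma_k$ and write $\rho_k=\sum_{i,j}c_{kij}f_{ki}\bar f_{kj}$. By the compactness of the unitary group, we may pass to a subsequence along which these bases converge to an orthonormal basis $\bff=(f_1,\ldots,f_u)$. Then $c_{kij}$ converges to the coefficient $c_{ij}$ in $\rho=\sum_{i,j}c_{ij}f_i\bar f_j$.

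Let $S$ be the set of pairs $(i,j)$ such that $c_{ij}\neq0$ and $\ord(f_if_j)\le N$, and let $\fb$ be the ideal generated by the $f_if_j$ for $(i,j)\in S$. Since $\fa(\rho,\bff)\subset\fb+\fm^{N+1}$, Proposition~\ref{prp:adapted} gives
\[
\min\{\ord_\delta\fb,(N+1)\mult\delta\}\le\ord_\delta\rho\le T\mult\delta
\]
for every curve $\delta$. As $T<N+1$, one has $L(\fb)\le T$. In particular, $S$ is not empty.

\textit{Step}~2.
Let $s$ be the greatest index which occurs in a pair in $S$. The function $f_s$ is a factor of a product of order at most $N$ whose other factor lies in $\fm$. Hence $\ord f_s\le N-1$.

The ring $R=\sO/f_s\sO$ is Cohen--Macaulay of dimension $d-1$. Thus $d-1$ general linear combinations
\[
h_a=\sum_{(i,j)\in S}\lambda_{aij}f_if_j\qquad(2\le a\le d)
\]
with $\lambda_{aij}\in\bC$ generate a reduction of $\fb R$, and the colength of this reduction equals $\mu(\fb R)$ \cite[chapters~8,~11]{HS06}. By Proposition~\ref{prp:exponent}(\ref{itm:exponent-mult}), the colength $b$ of $(f_s,h_2,\ldots,h_d)\sO$ satisfies
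\[
b=\mu(\fb R)\le T^{d-1}\ord f_s\le B.
\]

\textit{Step}~3.
With the same coefficients, we set
\[
h_{ka}=\sum_{(i,j)\in S}\lambda_{aij}f_{ki}f_{kj},\qquad\fq_k=(f_{ks},h_{k2},\ldots,h_{kd})\sO.
\]
The generators of $\fq_k$ converge to $f_s,h_2,\ldots,h_d$. By the lower semi-continuity of the rank of a matrix, $\dim\sO/(\fq_k+\fm^{b+1})\le b$ for large $k$. The chain of ideals $\fq_k+\fm^i$ for $0\le i\le b+1$ is then not strictly decreasing, and Nakayama's lemma yields $\fm^b\subset\fq_k$. Consequently $\dim\sO/\fq_k\le b\le B$.

On the other hand, for large $k$ one has $c_{kij}\neq0$ for all $(i,j)\in S$. The equality in Proposition~\ref{prp:adapted} shows that $\ord_{\gamma_k}f_{ki}+\ord_{\gamma_k}f_{kj}\ge m_k$ for these pairs. Both orders are at most $\ord_{\gamma_k}f_{ks}$ because $i,j\le s$. Lemma~\ref{lem:bezout} now gives $\dim\sO/\fq_k\ge m_k/e_k>B$, which is a contradiction.
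\end{proof}

The next example is modelled on D'Angelo's pseudoconvex examples \cite{DA82}, \cite{DA93}, with squares of absolute values replaced by indefinite terms.

\begin{example}\label{exl:sharp}
Let $n=d+1$ and let $T\ge2d$ be an integer. Consider the hypersurface $M$ in $\bC^n$ defined about the origin by
\[
r=2\re\biggl(z_n+\sum_{j=1}^{d-1}(z_j^{T-j}-z_nz_{j+1})\bar z_j^{\,j}+z_d^{T-d}\bar z_d^{\,d}\biggr).
\]
By Remark~\ref{rmk:normal}, $\Delta(M,0)$ is the type of the homogeneous polynomial $\rho=2\re\sum_{j=1}^dz_j^{T-j}\bar z_j^{\,j}$. If a curve $\gamma$ has leading term $(c_1,\ldots,c_d)t^e$, then the part of degree $Te$ in $\rho\circ\gamma$ is
\[
\sum_{j=1}^d2\re\bigl(c_j^{T-j}\bar c_j^{\,j}\,t^{(T-j)e}\bar t^{je}\bigr).
\]
Since $j\le T/2$, different summands involve different monomials. The $j$-th summand is non-zero whenever $c_j\neq0$, and this includes the case $j=T/2$, where it equals $2\abs{c_j}^T\abs{t}^{Te}$. Thus $\Delta(M,0)=T$.

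For a small non-zero purely imaginary number $\sigma$, the point $p=(0,\ldots,0,\sigma)$ lies on $M$. Consider the curve of multiplicity one through $p$ given by
\[
z_1=t,\qquad z_{j+1}=\sigma^{-1}z_j^{T-j}\quad(1\le j\le d-1),\qquad z_n=\sigma.
\]
On this curve, $z_d$ has order $\prod_{j=1}^{d-1}(T-j)$ and $r$ reduces to $2\re(z_d^{T-d}\bar z_d^{\,d})$. Hence $\Delta(M,p)\ge T(T-1)\cdots(T-d+1)$.
\end{example}

\section{Polynomials in two variables}\label{sct:two}
In this section, $d=2$ and the coordinates are denoted by $x,y$. The first half of the next proof recovers P\l oski's restriction $a\le N-1$ \cite{P88}. The second half uses the product structure to improve it.

\begin{proposition}\label{prp:restriction}
Let $\fa$ be an ideal generated by products of two elements in $\fm$. If $L(\fa)=N+b/a$ for an integer $N$ and coprime integers $0<b<a$, then $a\le N-2$.
\end{proposition}

\begin{proof}
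By Proposition~\ref{prp:exponent}(\ref{itm:exponent-rees}), $L(\fa)=m/e$ with $m=\ord_E\fa$ and $e=\ord_E\fm$ for a Rees divisor $E$ of $\fa$. Since $a$ divides $e$, it suffices to show that $e\le N-2$. As $e\ge2$, the centre of $E$ on the blow-up of the origin is a point. We choose linear coordinates so that this point corresponds to the line $(y=0)$.

Let $h$ be a general linear combination of finitely many generators of $\fa$. On a log resolution of $\fa\fm$, the strict transform of $(h=0)$ moves in a free linear system, which has positive degree on $E$ because $E$ is a Rees divisor. Hence it meets $E$ transversally at a point on no other exceptional curve. This yields a branch of $(h=0)$ whose normalisation $\gamma$ satisfies
\[
\ord_\gamma\fa=m,\qquad\ord_\gamma x=e,\qquad\ord_\gamma y\ge e+1.
\]
By the generality of $h$, the intersection number $\dim\sO/(y,h)\sO$ is the order of $\fa$ along the line $(y=0)$. This is an integer not greater than $L(\fa)$. Thus
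\[
e+1\le\ord_\gamma y\le\dim\sO/(y,h)\sO\le N.
\]

Suppose that $e=N-1$. Then $\ord_\gamma y=e+1$, and $(h=0)$ consists of the single reduced branch $\gamma$. Hence $\ord h=e$, so $\fa$ has a generator $f_1f_2$ of order at most $e$ with $f_1,f_2\in\fm$. Each order $k_i=\ord f_i$ is less than $e$.

Along $\gamma$, the monomials of degree $k_i$ have the distinct orders $k_ie,\ldots,k_ie+k_i$, whilst those of higher degree have order at least $k_ie+e$. Therefore $\ord_\gamma f_i\le k_i(e+1)$. It follows that $m\le e(e+1)=eN$, which contradicts $m/e>N$.
\end{proof}

All the numbers allowed by the proposition do occur.

\begin{proposition}\label{prp:existence}
\begin{enumerate}
\item\label{itm:existence-int}
For an integer $N\ge2$, the polynomial $\rho=\abs{x}^2+2\re(y^{N-1}\bar y)$ has type $N$.
\item\label{itm:existence-frac}
For integers $0<b<a\le N-2$, the polynomial
\[
\rho=2\re(f\bar x+x^{N-b}\bar y^b+y^{N-1}\bar y),\qquad f=y^a-x^{a+1},
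\]
has type $N+b/a$.
\end{enumerate}
\end{proposition}

\begin{proof}
For a curve $\gamma$, we set $\alpha=\ord_\gamma x$ and $\beta=\ord_\gamma y$, one of which may be infinite. The coefficient of $\bar t^i$ means that in the expansion of $\rho\circ\gamma$ as a power series in $\bar t$, so it is a power series in $t$.

We begin with (\ref{itm:existence-int}), which is clear for $N=2$. Let $N\ge3$. If $\alpha\le\beta$, then $\ord_\gamma\rho=2\alpha$. If $\beta<\alpha$, then the coefficient of $\bar t^\beta$ is a non-zero constant multiple of $y^{N-1}\circ\gamma$, and $\ord_\gamma\rho\le N\beta$. The $y$-axis attains the ratio $N$.

We proceed to (\ref{itm:existence-frac}). Note that $a\ge2$ and $N-b\ge3$. The function $f$ vanishes on the curve $(t^a,t^{a+1})$, along which $\rho$ has order at least $aN+b$. Thus $\Delta(\rho)\ge N+b/a$. For the opposite inequality, we examine the six terms
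\[
f\bar x,\quad x\bar f,\quad x^{N-b}\bar y^b,\quad y^b\bar x^{N-b},\quad y^{N-1}\bar y,\quad y\bar y^{N-1}
\]
along an arbitrary curve $\gamma$.

Suppose that $\alpha=\beta$. The part of least degree in $\rho$ is $y^a\bar x+x\bar y^a$, and its two terms have different leading monomials along $\gamma$. Hence $\ord_\gamma\rho=(a+1)\alpha<N\alpha$.

Suppose that $\beta<\alpha$. Only $y^{N-1}\bar y$, and also $x^{N-1}\bar y$ when $b=1$, can contribute to the coefficient of $\bar t^\beta$. This coefficient therefore has order $(N-1)\beta$, and $\ord_\gamma\rho\le N\beta$.

Suppose that $\alpha<\beta$ and set $\varphi=\ord_\gamma f$. The coefficient of $\bar t^\alpha$ is a non-zero constant multiple of $f\circ\gamma$, so $\ord_\gamma\rho\le\alpha+\varphi$. We may thus assume that $\varphi>(N-1)\alpha\ge(a+1)\alpha$. This forces $a\beta=(a+1)\alpha$. The leading monomial
\[
t^{(N-b)\alpha}\bar t^{b\beta}
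\]
of $x^{N-b}\bar y^b$ along $\gamma$ then has degree $(N+b/a)\alpha$, and it suffices to show that it occurs in none of the other five terms. It does not occur in $f\bar x$ or $x\bar f$, since $\varphi>(N-b)\alpha$ and $\varphi>a\beta>b\beta$. The term $y^b\bar x^{N-b}$ has the same order but a different leading monomial, since $b\beta/\alpha=b+b/a$ is not an integer. The last two terms have order $N\beta=(N+N/a)\alpha$, which is greater than $(N+b/a)\alpha$.
\end{proof}

\section{Proof of theorems}
It remains to transfer the results from polynomials to hypersurfaces. Whenever we use Lemma~\ref{lem:normal}, we set $d=n-1$ and take $V$ to be the space of holomorphic polynomials of degree less than $l$ without constant term. Then $V\subset\fm$, and $\rho_p\in V\bar V$ because $\rho_p$ is mixed.

\begin{lemma}\label{lem:curve}
Let $p\in M$ be a smooth real hypersurface in $\bC^n$ defined by $r$. Let $l\ge2$ be an integer and set $T=\min\{\Delta(M,p),l\}$. Then there exists a curve $\gamma$ through $p$ with $\mult\gamma\le T^{n-2}$ and $\ord(r\circ\gamma)\ge T\mult\gamma$.
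\end{lemma}

\begin{proof}
Apply Theorem~\ref{thm:ideal}(\ref{itm:ideal-curve}) to the polynomial $\rho_p$ in Lemma~\ref{lem:normal} and compose the resulting curve with $\iota_p$. The multiplicity is unchanged, and the inequality follows from \eqref{eqn:truncate}.
\end{proof}

\begin{proof}[Proof of Theorems~\textup{\ref{thm:main}} and~\textup{\ref{thm:curve}}]
Theorem~\ref{thm:curve} is Lemma~\ref{lem:curve} for $l>\Delta(M,p)$. By that theorem, a type not greater than $c$ is a rational number between $2$ and $c$ with denominator at most $c^{n-2}$. This proves Theorem~\ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{thm:local}}]
Set $B=(\rd{T}-1)T^{n-2}$ and use Lemma~\ref{lem:normal} with $l>\max\{T,B\}$. Then $\Delta(\rho_{p_0})=T$. If a sequence of points $p_k$ in $M$ converges to $p_0$, then $\rho_{p_k}$ converges to $\rho_{p_0}$. By Theorem~\ref{thm:limit}, $\Delta(\rho_{p_k})\le B<l$ for large $k$, and hence $\Delta(M,p_k)\le B$. This is the first assertion. The second is Example~\ref{exl:sharp}.
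\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{thm:three}}]
Suppose that $T=\Delta(M,p)$ is finite and use Lemma~\ref{lem:normal} with $l>T$. Then $T\ge2$, and by Theorem~\ref{thm:ideal}(\ref{itm:ideal-basis}), $T=L(\fa(\rho_p,\bff)+\fm^l)$ for some basis $\bff$ of $V$. This ideal is generated by products of two elements in $\fm$. Thus $T$ belongs to the stated list by Proposition~\ref{prp:restriction}.

Conversely, the polynomials $\rho$ in Proposition~\ref{prp:existence} are real-valued and mixed. By Remark~\ref{rmk:normal}, the hypersurfaces $2\re z_3+\rho(z_1,z_2)=0$ realise all the numbers in the list at the origin.
\end{proof}

\begin{proof}[Proof of Corollary~\textup{\ref{crl:main}}]
For (\ref{itm:main-q}), identify each subspace $P$ with $\bC^{n-q+1}$ so that $p$ is the origin. Suppose that $T_P=\Delta(r|_P)$ is finite, and choose an integer $l>T_P$. We apply Theorem~\ref{thm:ideal}(\ref{itm:ideal-curve}) to the Taylor polynomial of $r|_P$ of degree less than $l$, now taking $V$ to be the space of all holomorphic polynomials of degree less than $l$. By \eqref{eqn:truncate}, $T_P$ is attained by a curve of multiplicity at most $T_P^{n-q}$. Hence $T_P$ takes only finitely many values below $T+1$, and the infimum $T$ is one of them.

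For (\ref{itm:main-semi}), fix an integer $l\ge c$. By Lemma~\ref{lem:curve}, $\Delta(M,p)\ge c$ if and only if there exist an integer $1\le e\le l^{n-2}$ and a curve $\gamma$ of multiplicity $e$ such that $\ord(r\circ\gamma)\ge ce$. For fixed $e$, this is a system of real polynomial equations and inequalities in the Taylor coefficients of $\gamma$ of degree less than $ce$ and those of $r$ of degree less than $c$. The Tarski--Seidenberg theorem eliminates the former. If $r$ is real analytic, then the latter are real analytic functions of $p$, which gives the last assertion.
\end{proof}

\end{document}
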